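\documentclass[11pt]{article}
\usepackage{parskip,amsmath,amssymb,amsthm,enumitem}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\alg}{\mathbf{A}}
\newcommand{\SD}{\mathrm{SD}(\wedge)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\dec}{dec}

\title{Complexity Trichotomies for Online Constraint Satisfaction with and without Predictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A complexity theory for online problems should tell us, from the description of a problem, how hard the problem is and how much predictions help. We give such a classification for all constraint satisfaction problems with a finite language over a finite domain. Variables and constraints arrive online, and an algorithm must maintain a solution while changing few values.

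Without predictions, the number of changes per variable is constant for languages of width~1, polylogarithmic for all other languages of bounded width, and at least linear for the rest. The linear bound also holds for randomized algorithms. When the algorithm starts from a predicted solution with $\eta$ errors, the deterministic total number of changes is $O(\eta)$ if the language with constants has finite duality. Otherwise, it is $\eta\log^{\Theta(1)}\eta$ if the language has a near-unanimity polymorphism, and $\Omega(\eta^2)$ if it does not. All bounds are unconditional.
\end{abstract}

\section{Introduction}

The most complete results in complexity theory classify a whole family of problems at once. The standard example is the family of constraint satisfaction problems (CSPs). It has one problem for each finite set $\Gamma$ of relations on a finite domain, and the algebraic properties of $\Gamma$ determine whether that problem is in P or NP-complete~\cite{Bu17,Z20}. Our aim is a classification of the same scope for online computation.

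An \emph{online algorithm} must respond to each request without knowing the later ones. An algorithm \emph{with predictions} also receives unreliable information about the solution, and its cost should grow slowly with the error of that information~\cite{LV21}. Berg, Boyar, Favrholdt, and Larsen~\cite{BBFL25} began a complexity theory for this setting. They defined hierarchies of classes based on string guessing, and placed problems such as Vertex Cover and 2-SAT Deletion relative to them by individual reductions. Their framework covers deterministic algorithms with binary predictions. They name other kinds of predictions as the main open problem, and they also ask about further problems and about randomization.

We consider these questions for all CSPs, with predictions from an arbitrary finite domain. Variables and constraints arrive over time, and the algorithm must always hold a solution. Unlike in~\cite{BBFL25}, it may revise earlier decisions, and we count the revisions. This measure is known as \emph{recourse}; see, e.g., \cite{BHR19,BFKL22}. Some recourse is unavoidable unless one constant assignment satisfies every relation. Indeed, among many isolated variables several get the same value, and the next constraint can forbid this.

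Our main contribution is two trichotomies, illustrated in Table~\ref{tab}. Without predictions (Theorem~\ref{thm:without}), the optimal worst-case number of changes to one of $n$ variables is
\begin{itemize}
\item $O(1)$ if $\Gamma$ has width~1,
\item between $\Omega(\log n)$ and $O(\log^9 n)$ for every other $\Gamma$ of bounded width, and
\item $\Omega(n)$ otherwise, even on average over the variables and with randomization.
\end{itemize}
Starting from a prediction with $\eta$ errors (Theorem~\ref{thm:with}), the optimal deterministic total number of changes is
\begin{itemize}
\item $O(\eta)$ if $\Gamma$ with constants has finite duality,
\item between $\Omega(\eta\sqrt{\log\eta})$ and $O(\eta\log^8\eta)$ for every other $\Gamma$ with a near-unanimity polymorphism, and
\item $\Omega(\eta^2)$ otherwise.
\end{itemize}
An offline algorithm needs exactly $\eta$ changes, so the competitive ratio is always constant, polylogarithmic, or at least linear in $\eta$. As usual in competitive analysis, running time is not restricted.

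\begin{table}[tb]
\centering
\begin{tabular}{lcc}
\hline
Language & Without predictions & With predictions\\
 & (per variable) & (in total)\\
\hline
Vertex Cover constraints, $x\vee y$ & $O(1)$ & $O(\eta)$\\
Implications, $x\to y$ & $O(1)$ & $\eta\log^{\Theta(1)}\eta$\\
2-SAT, 2-Coloring & $\log^{\Theta(1)}n$ & $\eta\log^{\Theta(1)}\eta$\\
Horn 3-SAT & $O(1)$ & $\Omega(\eta^2)$\\
Linear equations, 3-Coloring & $\Omega(n)$ & $\Omega(\eta^2)$\\
\hline
\end{tabular}
\caption{The number of changes for some standard languages.}
\label{tab}
\end{table}

Recourse has mostly been studied one problem at a time. For instance, $\Theta(\log n)$ amortized changes are needed and suffice for 2-Coloring; see~\cite{BDFPZ20}. General results exist for fractional packing and covering when constraints may be slightly violated~\cite{BBLS23}. We know of no published near-linear bound even for 2-SAT. The closest classification is by Wang and Yoshida~\cite{WY26}, who study how much a solution to a Boolean CSP must change when a random constraint is deleted. Finite duality is their boundary for exact solutions, and bounded width is their boundary for approximate ones. Exact 2-Coloring already has linear sensitivity in their model, so bounds of that kind do not give ours.

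The main work lies in the two polylogarithmic upper bounds. We attach a real \emph{label} to each statement ``the value of $v$ lies in $A$''. The labels respect all implications between the statements, yet they rarely change (Section~\ref{sec:labels}). This task is akin to incremental topological ordering~\cite{HKMST12}. Each variable then obtains its value from its own labels by a fixed rule (Section~\ref{sec:rounding}).

Several ingredients come from other areas. Our potential uses von Neumann entropy to control matchings, in the spirit of Kerenidis and de Wolf~\cite{KW04}. It is localized at each distance scale by exponential weights, much as in the clustering of~\cite{MPX13}. Deriving local consistency from numbers that increase along constraints goes back to Barto and Kozik~\cite{BK16}; see also~\cite{Br22}. Preserving consistency by absorption follows~\cite{K21,DKKMMO19}.

\section{Preliminaries}

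A \emph{constraint language} $\Gamma$ is a finite set of nonempty relations on a finite domain $D$, with $|D|\geqslant2$. We let $r\geqslant2$ bound their arities. A \emph{constraint} $R(v_1,\ldots,v_\ell)$ applies a relation to variables, and an \emph{instance} is a set of constraints. Constants hidden in asymptotic notation may depend on $\Gamma$.

\subsection{Online Constraint Satisfaction}

\begin{definition}
An input to \emph{Online CSP$(\Gamma)$} is a finite sequence of requests. Each request reveals finitely many new variables and finitely many constraints over $\Gamma$ on the variables revealed so far. The whole instance is satisfiable. After each request, the algorithm must hold a solution to the revealed constraints. A \emph{change} is the assignment of a different value to a variable.

\emph{Without predictions}, the algorithm chooses the first value of each variable for free. \emph{With predictions}, each variable $v$ arrives with a prediction $\hat x_v\in D$, which is its first value. The \emph{error} is the smallest Hamming distance from $\hat x$ to a solution of the whole instance.
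\end{definition}

\begin{definition}
Without predictions, $\ch_\Gamma(n)$ is the least $b$ such that some deterministic algorithm changes each variable at most $b$ times on every input with at most $n$ variables. With predictions, $\cost_\Gamma(\eta)$ is the least $b$ such that some deterministic algorithm makes at most $b$ changes in total on every input with error at most $\eta$.
\end{definition}

Our deterministic upper bounds are attained without knowledge of $n$ or $\eta$.

\subsection{Classes of Constraint Languages}

We refer to~\cite{BKW17} for background. A \emph{polymorphism} of $\Gamma$ is an operation on $D$ that, applied coordinatewise, preserves every relation of $\Gamma$. It is \emph{idempotent} if $f(a,\ldots,a)=a$ for all $a$. An operation of arity at least~3 is \emph{near-unanimity} if it returns $a$ whenever all but at most one argument equal $a$. The \emph{core} of $\Gamma$ is its restriction to the image of a unary polymorphism with smallest image. An instance is satisfiable if and only if it has a solution in the core.

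The language has \emph{bounded width} if local consistency checking decides satisfiability. It has \emph{width~1}~\cite{FV98} if there is a map $F$ from the nonempty subsets of $D$ to $D$ such that
\begin{equation}\label{eq:width1}
(F(\pr_1R'),\ldots,F(\pr_\ell R'))\in R\quad\text{whenever }\emptyset\neq R'\subseteq R\in\Gamma,
\end{equation}
where $\pr_i$ is the projection to coordinate $i$. It has \emph{finite duality} if there are finitely many unsatisfiable instances such that every unsatisfiable instance contains a homomorphic image of one of them. We write $\Gamma^c$ for $\Gamma$ together with all unary relations $\{a\}$. A \emph{tree} is an instance whose variable--constraint incidence multigraph is a tree.

An algebra is $\SD$ if it generates a congruence meet-semidistributive variety. Every algebra with a near-unanimity operation is $\SD$. An \emph{arc consistent instance over an algebra} has a nonempty domain $B_v$ for each variable $v$. Its relations are preserved by the algebra, and $\pr_iR=B_{v_i}$ for each constraint $R(v_1,\ldots,v_\ell)$ and each $i$.

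A \emph{step} $\sigma$ from $v_i$ to $v_j$ is a constraint together with two positions $i,j$. For $A\subseteq B_{v_i}$, let $A+\sigma=\{a_j\mid a\in R,\ a_i\in A\}$, and let $-\sigma$ be the reversed step. A \emph{pattern} is a walk made of steps, and $A+p$ and $A-p$ are defined by composition. We write $p+q$ for concatenation and $jp$ for repetition. A \emph{realization} of a pattern chooses a tuple for each step, such that consecutive tuples agree where their steps meet.

We use the following known results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{k:bw} (\cite{LZ07,BK14,BOP18}; see~\cite{BKW17}) If $\Gamma$ has bounded width, the idempotent polymorphisms of its core form an $\SD$ algebra. Otherwise, there are a prime $p$ and maps $\enc\colon\ZZ_p\to D^m$ and $\dec\colon D^m\to\ZZ_p$ with the following property. Each of the relations $x+y=z$ and $x=a$, $a\in\ZZ_p$, has a formula built from $\Gamma$, $=$, $\wedge$, and $\exists$, with $m$ free variables per argument. The map $\enc$ sends tuples of the relation to tuples satisfying the formula, and $\dec$ sends tuples satisfying the formula to tuples of the relation.
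\item\label{k:pq} (\cite{K21}; see also~\cite[Section~3.13]{Br22}) Consider a finite arc consistent instance over a finite idempotent $\SD$ algebra. Suppose that for each variable $v$ and all patterns $p,q$ from $v$ to $v$, there is a $j$ such that $a\in\{a\}+j(p+q)+p$ for all $a\in B_v$. Then the instance has a solution.
\item\label{k:fd} (\cite{NT00,LLT07}) If $\Gamma^c$ has finite duality, its finitely many unsatisfiable instances can be chosen to be trees. If not, the two projections $\pi_1,\pi_2$ lie in different components of the following graph. The vertices are the idempotent binary polymorphisms, and $f,g$ are adjacent if
\begin{equation}\label{eq:tie}
(f_1(a_1,b_1),\ldots,f_\ell(a_\ell,b_\ell))\in R
\end{equation}
for all $R\in\Gamma$, all $a,b\in R$, and all $f_1,\ldots,f_\ell\in\{f,g\}$.
\item\label{k:nu} (\cite{B13}) $\Gamma$ has a near-unanimity polymorphism if it has polymorphisms $g_1,\ldots,g_k$ satisfying
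\begin{gather*}
g_1(x,x,y)=x,\qquad g_k(x,y,y)=y,\qquad g_i(x,y,x)=x\ \ (i\leqslant k),\\
g_i(x,y,y)=g_{i+1}(x,x,y)\ \ (i<k).
\end{gather*}
\end{enumerate}
\end{theorem}

Item~\ref{k:nu} is stated in~\cite{B13} for J\'onsson chains. Under the identities above, $x$, $g_1(x,y,z)$, $g_1(x,z,z)$, $g_2(x,y,z),\ldots,g_k(x,z,z)$ is such a chain.

\section{Stable Labels: A Tool for Shrinking Solution Sets}\label{sec:labels}

In this section, we work with arbitrary finite sets. We are given a finite set $\Omega$ and subsets $E_1,\ldots,E_N$ and $W_1,\ldots,W_N$ of it, where $N\geqslant2$. Nonempty sets $\Omega=S_0\supseteq S_1\supseteq\cdots\supseteq S_T$ are revealed one at a time. Let
\[m=\min_{x\in S_T}|\{u\mid x\in W_u\}|.\]
Later, $S_t$ will be the current solution set, $E_u$ a statement about one variable, and $W_u$ the event that this variable is mispredicted.

\begin{theorem}\label{thm:labels}
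Fix $0<\eps\leqslant\frac12$. There is a deterministic online algorithm that outputs, for each $t$, a distribution $\mu_t$ with support exactly $S_t$ and labels $z_t\colon\{1,\ldots,N\}\to\RR$ such that the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} $|z_t(u)-\mu_t(E_u)|\leqslant\eps$.
\item\label{L2} If $E_u\cap S_t\subseteq E_v$, then $z_t(u)\leqslant z_t(v)$. If $z_t(u)=z_t(v)$, then $E_u\cap S_t=E_v\cap S_t$.
\item\label{L3} $\sum_u\mu_t(W_u)\leqslant2m+1$.
\item\label{L4} Only $O((m+1)\log^8N)$ pairs $(t,u)$ have both $z_t(u)\neq z_{t-1}(u)$ and $\max\{\mu_{t-1}(W_u),\mu_t(W_u)\}\geqslant\eps$.
\end{enumerate}
\end{theorem}

The distribution $\mu_t$ will maximize a concave potential. When the maximum drops only a little, all distances between the events are nearly preserved, except at a few indices. Only those indices need new labels.

By adding empty sets, we assume that $N$ is large in terms of $\eps$. Let
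\[\Lambda=\ln N,\qquad\theta=\frac{\eps}{100\Lambda},\qquad\kappa=\frac{\theta^2}{2^{17}\Lambda},\qquad L=\frac{3000\Lambda^3}{\eps},\qquad\lambda=2|\Delta|L,\]
where $\Delta$ is the set of powers of two in $[N^{-3},16]$. Let $X_u$ be the indicator of $E_u$. For a distribution $\mu$ on $\Omega$, define
\[d_\mu(u,v)=\Pr\nolimits_\mu[X_u\neq X_v]\qquad\text{and}\qquad e_\mu(u,v)=\mu(E_u)-\mu(E_v).\]
Then $d_\mu$ is a pseudometric.

\subsection{Introducing the Potential}

For a concave function $g$, let $\gap(g;x,x')=g(\frac{x+x'}2)-\frac{g(x)+g(x')}2$. Let $s(x)=x\ln(N^5/x)$, with $s(0)=0$. This function is concave, and it is increasing on $[0,N^4]$. The inequality $(1+a)\ln(1+a)+(1-a)\ln(1-a)\geqslant a^2$ gives
\begin{equation}\label{eq:scalar}
\gap(s;x,x')\geqslant\frac{(x-x')^2}{4(x+x')},
\end{equation}
where, as below, $0/0$ is read as $0$.

On positive semidefinite matrices, $\tr s$ is the von Neumann entropy plus a linear term. It is concave, and it does not decrease when the off-diagonal blocks of a block matrix are set to zero. By monotonicity of quantum relative entropy~\cite{L75}, any orthonormal vectors $w_i$ satisfy
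\begin{equation}\label{eq:holevo}
\gap(\tr s;G,G')\geqslant\sum_i\gap(s;w_i^\top Gw_i,\,w_i^\top G'w_i).
\end{equation}

A \emph{weighting} $\nu$ gives each index $u$ a vector $\nu_u$. This vector is either a probability distribution on $\{1,\ldots,N\}$, and then $u$ is \emph{active}, or it is zero. For $\delta\in\Delta$, define a matrix $G_\delta(\mu,\nu)$ indexed by triples $(u,c,b)$, where $u,c\in\{1,\ldots,N\}$ and $b\in\{0,1\}$. The entry in row $(u,c,b)$ and column $(v,c,b)$ is
\[\frac{\sqrt{\nu_u(c)\nu_v(c)}}{\delta}\cdot\Pr\nolimits_\mu[X_c=b,\ X_u=X_v=1-b],\]
and entries between different pairs $(c,b)$ are zero. This matrix is linear in $\mu$, and each of its blocks is a Gram matrix. The diagonal entries with first index $u$ sum to
\[a_u=\sum_c\nu_u(c)\,d_\mu(u,c)/\delta,\]
so the trace is at most $N^4$. For active $u$, let
\[\beta_u=a_u+\sum_c\nu_u(c)\ln(N\nu_u(c))\geqslant a_u.\]
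The \emph{price} of $u$ is $350\Lambda^2\beta_u+s(\mu(E_u))+s(\mu(W_u))$ if $u$ is active, and $L\mu(W_u)$ otherwise. Let $f_\delta(\mu,\nu)$ be $\tr s(G_\delta(\mu,\nu))$ plus the sum of all prices. The potential is
\[\Phi(\mu)=\sum_{\delta\in\Delta}\min_\nu f_\delta(\mu,\nu)+\frac{H(\mu)}{1+\ln|\Omega|}-\lambda\sum_u\mu(W_u),\]
where $H$ is Shannon entropy. The minima exist by compactness. Each $f_\delta$ is continuous, and concave in $\mu$, so $\Phi$ is continuous and concave. Each minimum is nonnegative, and taking $\nu=0$ bounds it by $L\sum_u\mu(W_u)$. Hence,
\begin{equation}\label{eq:range}
-\lambda\sum_u\mu(W_u)\leqslant\Phi(\mu)\leqslant1-\frac\lambda2\sum_u\mu(W_u).
\end{equation}

First, we describe the minimizing weightings. Given $\mu$ and $\delta$, let $g_u$ be the distribution with $g_u(c)$ proportional to $\exp(-d_\mu(u,c)/\delta)$.

\begin{lemma}\label{lem:minimizer}
Let $\nu$ minimize $f_\delta(\mu,\cdot)$, and let $\mu(W_u)\geqslant\eps/8$. Then $u$ is active, $a_u\leqslant2\Lambda$, and $\nu_u$ is within total variation distance $\frac1{10}$ of $g_u$.
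\end{lemma}
\begin{proof}
Whenever $u$ is active,
\begin{equation}\label{eq:gibbs}
\beta_u=\KL(\nu_u\|g_u)+\Lambda-\ln\sum_c\exp(-d_\mu(u,c)/\delta),
\end{equation}
and the last sum is at least $1$. So the choice $\nu_u=g_u$ has $a_u\leqslant\beta_u\leqslant\Lambda$ and price at most $350\Lambda^3+10\Lambda$.

Let $G^-$ be $G=G_\delta(\mu,\nu)$ without the $2N$ rows and columns with first index $u$. By eigenvalue interlacing, $\tr s(G)\geqslant\tr s(G^-)$. Now replace $\nu_u$ by $g_u$. By deleting the off-diagonal entries in those rows and columns, we bound the new value of $\tr s$ by
\[\tr s(G^-)+2N\cdot s\!\left(\frac{\Lambda}{2N}\right)\leqslant\tr s(G)+7\Lambda^2.\]
By minimality, the price of $u$ under $\nu$ exceeds its price under $g_u$ by at most $7\Lambda^2$. In particular, it is less than $375\Lambda^3=L\eps/8$, so $u$ is active. By~\eqref{eq:gibbs}, $\KL(\nu_u\|g_u)\leqslant\frac1{50}$ and $a_u\leqslant\Lambda+\frac1{50}$. Pinsker's inequality gives the last claim.
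\end{proof}

The next lemma is the central property of $\Phi$. It controls all pairs outside one small set, each relative to its own distance.

\begin{lemma}\label{lem:stability}
Let $\mu,\mu'$ be distributions with midpoint $\bar\mu$. Call $u$ \emph{heavy} if $\bar\mu(W_u)\geqslant\eps/8$. There is a set $Z$ of at most $2\gap(\Phi;\mu,\mu')/\kappa$ indices such that, for all heavy $u,v\notin Z$,
\begin{enumerate}[label=(\alph*)]
\item\label{s:a} $|\mu(E_u)-\mu'(E_u)|$ and $|\mu(W_u)-\mu'(W_u)|$ are at most $\theta$, and
\item\label{s:b} $|d_\mu(u,v)-d_{\mu'}(u,v)|$ and $|e_\mu(u,v)-e_{\mu'}(u,v)|$ are at most $\theta\,(d_{\bar\mu}(u,v)+N^{-3})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $\delta$, fix a minimizer $\nu^\delta$ of $f_\delta(\bar\mu,\cdot)$. Then
\[\gap(\Phi;\mu,\mu')\geqslant\sum_\delta\gap(f_\delta(\cdot,\nu^\delta);\mu,\mu'),\]
and every matrix term and price contributes a nonnegative amount to this sum. Take a maximal matching among the heavy pairs violating~\ref{s:b}. Let $Z$ consist of its endpoints and the heavy indices violating~\ref{s:a}. It suffices to find a separate contribution of at least $\kappa$ for each such index and each matched pair.

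A heavy index violating~\ref{s:a} is active. By~\eqref{eq:scalar}, its price contributes at least $\theta^2/8\geqslant\kappa$.

Assign a matched pair $\{u,v\}$ to the scale $\delta\in\Delta$ with
\[8\leqslant\delta/(d_{\bar\mu}(u,v)+N^{-3})<16,\]
and write $\nu=\nu^\delta$. By the triangle inequality, $g_u(c)\geqslant\exp(-\frac14)g_v(c)\geqslant\frac34g_v(c)$ for all $c$. Lemma~\ref{lem:minimizer} then gives $\sum_c\min\{\nu_u(c),\nu_v(c)\}\geqslant\frac34-\frac15\geqslant\frac12$. Therefore,
\[\omega=\sum_c\omega_c\geqslant\frac14,\qquad\text{where }\omega_c=\frac{\nu_u(c)\nu_v(c)}{\nu_u(c)+\nu_v(c)}.\]
Let $M$ and $M'$ be the principal submatrices of $G_\delta(\mu,\nu)$ and $G_\delta(\mu',\nu)$ on the triples with first index $u$ or $v$. By Lemma~\ref{lem:minimizer}, $\tr(M+M')\leqslant8\Lambda$.

We define two test matrices, using only those $c$ with $\omega_c>0$. Let $\Pi$ be the orthogonal projection onto the span of the vectors
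\[\sqrt{\nu_v(c)}\,\mathbf 1_{(u,c,b)}-\sqrt{\nu_u(c)}\,\mathbf 1_{(v,c,b)}.\]
Let $\Theta$ be diagonal, with entry $(-1)^b\omega_c/\nu_u(c)$ at $(u,c,b)$ and entry $-(-1)^b\omega_c/\nu_v(c)$ at $(v,c,b)$. Both have operator norm at most $1$, and
\begin{align*}
\tr(\Pi M)&=\sum_{c,b}\frac{\omega_c}\delta\Pr\nolimits_\mu[X_c=b,\ X_u\neq X_v]=\frac\omega\delta\,d_\mu(u,v),\\
\tr(\Theta M)&=\sum_c\frac{\omega_c}\delta\big(e_\mu(u,c)-e_\mu(v,c)\big)=\frac\omega\delta\,e_\mu(u,v).
\end{align*}
The same identities hold for $M'$ and $\mu'$. Since~\ref{s:b} is violated, the trace norm of $M-M'$ is at least $\theta/64$.

Choose an orthonormal eigenbasis of $M-M'$. Different matched pairs use disjoint coordinates, so~\eqref{eq:holevo} applies to the union of the bases assigned to one scale. By~\eqref{eq:scalar} and Cauchy--Schwarz, the basis for $\{u,v\}$ contributes at least
\[\frac{\|M-M'\|_1^2}{4\tr(M+M')}\geqslant\frac{(\theta/64)^2}{32\Lambda}=\kappa.\qedhere\]
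\end{proof}

\subsection{Constructing the Labels}

Let $\mu_t$ maximize $\Phi$ among the distributions on $S_t$. We abbreviate $\Phi(\mu_t)$, $d_{\mu_t}$, and $e_{\mu_t}$ by $\Phi_t$, $d_t$, and $e_t$. The support of $\mu_t$ is all of $S_t$. Indeed, mixing in a missing point with weight $\xi$ gains $\Omega(\xi\ln\frac1\xi)$ in the Shannon term and, by concavity, loses only $O(\xi)$ elsewhere, as $\xi\to0$. By~\eqref{eq:range},
\begin{equation}\label{eq:drop}
1\geqslant\Phi_0\geqslant\Phi_1\geqslant\cdots\geqslant\Phi_T\geqslant-\lambda m.
\end{equation}

\begin{lemma}\label{lem:relative}
Let $\tau\leqslant t$, let $Z$ be the set from Lemma~\ref{lem:stability} for $\mu_\tau$ and $\mu_t$, and let $K=\{u\notin Z\mid\mu_\tau(W_u)\geqslant\eps/4\}$. Then $|Z|\leqslant(\Phi_\tau-\Phi_t)/\kappa$. For all $u,v\in K$, both $|d_\tau(u,v)-d_t(u,v)|$ and $|e_\tau(u,v)-e_t(u,v)|$ are at most $3\theta d_t(u,v)$.
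\end{lemma}
\begin{proof}
The midpoint of $\mu_\tau$ and $\mu_t$ is a distribution on $S_\tau$, so its potential is at most $\Phi_\tau$. This gives the bound on $|Z|$.

Fix $u,v\in K$ and omit them from the notation. If $E_u$ and $E_v$ agree on $S_\tau$, all the quantities are zero. Otherwise, they differ at some $x\in S_\tau$, and we claim that $d_\tau\geqslant N^{-3}$. Let $\mu'$ be $\mu_\tau$ with the point $x$ mixed in at weight $N^{-2}$. By concavity, maximality of $\mu_\tau$, and~\eqref{eq:range},
\[2\gap(\Phi;\mu_\tau,\mu')\leqslant\Phi_\tau-\Phi(\mu')\leqslant N^{-2}(1+\lambda N)<\kappa.\]
So Lemma~\ref{lem:stability} holds for $\mu_\tau,\mu'$ with no exceptional indices. If $d_\tau<N^{-3}$, then $d_{\mu'}-d_\tau\geqslant N^{-2}/2$, while~\ref{s:b} bounds this difference by $\theta N^{-2}$. This proves the claim.

Now, let $y$ be the larger of the two differences in the statement. By~\ref{s:b} for $\mu_\tau,\mu_t$ and the claim,
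\[y\leqslant\theta\left(\tfrac12(d_\tau+d_t)+d_\tau\right)\leqslant\theta\left(2d_t+\tfrac32y\right),\]
and so $y\leqslant3\theta d_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:labels}]
Property~\ref{L3} follows from~\eqref{eq:range} and~\eqref{eq:drop}.

To keep the errors of Lemma~\ref{lem:relative} from accumulating, we arrange the times in a shallow tree. Let $k_t=\lfloor(\Phi_0-\Phi_t)/\kappa\rfloor$. By~\eqref{eq:drop}, $k_T=O((m+1)\Lambda^7)$, and in particular $k_T<N^2$. For $t\geqslant1$, let $I_t$ be the smallest dyadic interval $\{j2^\ell,\ldots,(j+1)2^\ell-1\}$ containing $k_{t-1}$ and $k_t$. The \emph{parent} of $t$ is the first time $\tau$ with $k_\tau\in I_t$. Note that $\tau<t$. Let $Z_t$ and $K_t$ be the sets of Lemma~\ref{lem:relative} for $\tau$ and $t$. The tree has three properties.
\begin{itemize}
\item If $\tau\geqslant1$, then $I_\tau\supsetneq I_t$. So the depth is at most $2\log_2N+2\leqslant4\Lambda-1$.
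\item Each $t'$ with $\tau<t'<t$ has $I_{t'}\subseteq I_t$, so its parent is at least $\tau$. Thus, $\tau$ is $t-1$ or an ancestor of $t-1$, and the times are in depth-first order. The tree paths between consecutive times therefore have at most $4\Lambda$ edges each, and together they use each edge at most twice.
\item We have $|Z_t|<|I_t|$, so $Z_t$ is empty if $|I_t|=1$. A longer interval occurs as $I_t$ at most once, namely when $k_t$ passes from its left half to its right half. Summing over the $O(\Lambda)$ lengths gives $\sum_t|Z_t|=O(\Lambda k_T)=O((m+1)\Lambda^8)$.
\end{itemize}

\textbf{Towards~\ref{L1} and~\ref{L2}:}
We write $z_t(u)=\mu_t(E_u)+o_t(u)$. At a time $t$ of depth $i$, with $\alpha=6\theta(i+1)\leqslant\eps$, we ensure that
\begin{equation}\label{eq:offset}
|o_t(u)|\leqslant\alpha\qquad\text{and}\qquad|o_t(u)-o_t(v)|\leqslant\alpha\,d_t(u,v),
\end{equation}
and that indices at positive distance have different labels.

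Suppose this holds at the parent $\tau$ of $t$, with constant $\alpha$. For $u\in K_t$, set $z_t(u)=z_\tau(u)$. For $u,v\in K_t$, Lemmas~\ref{lem:stability}\ref{s:a} and~\ref{lem:relative} give $|o_t(u)|\leqslant\alpha+\theta$ and
\[|o_t(u)-o_t(v)|\leqslant\big(\alpha(1+3\theta)+3\theta\big)d_t(u,v)\leqslant\alpha'd_t(u,v),\qquad\alpha'=\alpha+5\theta.\]
Extend $o_t$ to all indices by the formula $\min_{v\in K_t}(o_t(v)+\alpha'd_t(u,v))$, truncated to $[-\alpha',\alpha']$. If $K_t$ is empty or $t=0$, take $o_t=0$ instead.

Indices at distance zero form classes, and each class has one label. Different classes meeting $K_t$ have different labels, since they did at time $\tau$. Shift the labels of the other classes by sufficiently small amounts to make all class labels different. This adds at most $\theta$ to the constant, which establishes~\eqref{eq:offset}.

Property~\ref{L1} is immediate. If $E_u\cap S_t\subseteq E_v$, then $e_t(v,u)=d_t(u,v)$, so $z_t(v)\geqslant z_t(u)$ by~\eqref{eq:offset}. Equal labels imply distance zero. Since $\mu_t$ has support $S_t$, \ref{L2} follows.

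\textbf{Towards~\ref{L4}:}
Consider the tree path between $t-1$ and $t$. Suppose that $u$ is in none of the sets $Z_{t'}$ of its edges, and that $W_u$ has probability at least $\eps$ at one end. Walk along the path from that end. While the probability is at least $\eps/2$, Lemma~\ref{lem:stability}\ref{s:a} shows that the next edge changes it by at most $\theta$. Since $4\Lambda\theta<\eps/2$, it stays at least $\eps/2$. So $u$ is in the set $K_{t'}$ of every edge, and $z_t(u)=z_{t-1}(u)$. Hence, at most $2\sum_t|Z_t|$ pairs are counted in~\ref{L4}.
\end{proof}

\section{A Template for Online Algorithms via Rounding}\label{sec:rounding}

In this section, we turn labels into values. Let $\alg$ be an idempotent $\SD$ algebra on $D$. For $R\subseteq D^\ell$ and $A\subseteq D$, write $R[i,A]=\{a\in R\mid a_i\in A\}$.

\begin{definition}
A \emph{labeled relation} consists of a nonempty relation $R\subseteq D^\ell$ preserved by $\alg$ and functions $h_1,\ldots,h_\ell\colon2^D\to\RR$ such that the following hold.
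\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Some distribution $\pi$ on $R$ has $|h_i(A)-\pi(R[i,A])|\leqslant\eps$ for all $i$ and $A$.
\item\label{R2} If $R[i,A]\subseteq R[j,A']$, then $h_i(A)\leqslant h_j(A')$. If $h_i(A)=h_j(A')$, then $R[i,A]=R[j,A']$.
\end{enumerate}
\end{definition}

We view a finite family of labeled relations as an instance $\JJ$. Its variables are the functions $h$ that occur, and its constraints are $R(h_1,\ldots,h_\ell)$. Let $B_h=\{a\mid h(\{a\})\neq h(\emptyset)\}$. By~\ref{R2}, $B_{h_i}=\pr_iR$, so $\JJ$ is arc consistent, and $h$ is injective on the subsets of $B_h$. If $h_i=h_j$, then coordinates $i$ and $j$ agree throughout $R$, so we may delete repeated variables from each constraint.

\begin{lemma}\label{lem:walks}
Let $p,q$ be patterns from $h$ to $h$ in $\JJ$, let $a\in B_h$, and let $C=\{a\}+J(p+q)$, where $J=2^{|D|}$. Then $a\in C$ and $C\pm p=C\pm q=C$. Moreover, $\{b\}+J(p+q)=C$ for all $b\in C$. Consequently, $\JJ$ has a solution.
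\end{lemma}
\begin{proof}
Consider a step $\sigma$ from position $i$ to position $j$ of $R$, and let $A\subseteq B_{h_i}$. Then $R[i,A]\subseteq R[j,A+\sigma]$. By~\ref{R2}, $h_i(A)\leqslant h_j(A+\sigma)$, and equality implies $(A+\sigma)-\sigma=A$.

The labels of the sets $\{a\}+j(p+q)$ are thus nondecreasing in $j$. Since $h$ is injective on the subsets of $B_h$, these sets stabilize by $j=J$. So $C+p+q=C$, and equality holds at every step along this walk. Injectivity gives $C+p=C$, and then $C+q=C$. Reversing the steps gives $C-p=C-q=C$.

For $b\in C$, we have $a\in\{b\}-J(p+q)\subseteq C$. The same argument applied to $b$ shows that $\{b\}+J(p+q)\subseteq C$ contains $b$ and is closed under $\pm(p+q)$. This set therefore contains $a$, and hence all of $C$.

Finally, $a\in C=\{a\}+J(p+q)+p$, so Theorem~\ref{thm:known}\ref{k:pq} applies.
\end{proof}

To make use of predictions, we also need the solution to choose a value whenever that value is nearly certain.

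\begin{lemma}\label{lem:pinned}
Let $\alg=(D;f)$, where $f$ is a $k$-ary near-unanimity operation, and let $\eps=\frac1{6k}$. Then $\JJ$ has a solution $F$ such that $F(h)=a$ whenever $h(\{a\})\geqslant1-2\eps$.
\end{lemma}
\begin{proof}
Call $h$ \emph{pinned to $a$} if $h(\{a\})\geqslant1-2\eps$. By~\ref{R1}, such an $a$ is unique and lies in $B_h$. Let $B'_h=\{a\}$ in this case, and $B'_h=B_h$ otherwise. Then repeatedly choose a constraint and a position $i$, and shrink $B'_{h_i}$ to $\pr_i(R\cap\prod_jB'_{h_j})$, until nothing changes. Let $\JJ'$ be the restriction of $\JJ$ to the final sets. We verify the hypotheses of Theorem~\ref{thm:known}\ref{k:pq} for $\JJ'$.

\textbf{Towards nonempty domains:}
Consider rooted trees built from copies of the variables and constraints of $\JJ$. Some copies of pinned variables, called \emph{pins}, are fixed to their pinned values. The \emph{root set} of such a tree is the set of values taken by the root in its solutions. By induction on the shrinking steps, each $B'_h$ is the root set of some tree.

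Assume towards contradiction that some tree has no solution, and remove pins until every remaining pin is needed for this. There are then fewer than $k$ pins. Otherwise, we could take $k$ solutions, each ignoring a different pin, and apply $f$ to satisfy all pins. There is at least one pin, by arc consistency.

We claim that a tree with $j\geqslant1$ pins, root $h$, and root set $A$ satisfies
\[1-h(A)\leqslant(5j-3)\eps.\]
This holds for a single pinned variable. In a larger tree, discard all branches without pins, which is harmless by arc consistency. Split the tree into pieces at the root, counting a pin at the root as a piece. If this gives only one piece, split instead at the unique constraint containing the root, keeping the subtrees that have pins. If there is still only one piece, then $A$ arises from its root set by one step, which does not decrease the label. If there are $i\geqslant2$ pieces with $j_1,\ldots,j_i$ pins, then~\ref{R1}, induction, and a union bound give
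\[1-h(A)\leqslant\eps+\sum_{l=1}^i\big(\eps+(5j_l-3)\eps\big)=(5j-2i+1)\eps\leqslant(5j-3)\eps.\]
For $j<k$, the claim gives $h(A)\geqslant\frac16>\eps\geqslant h(\emptyset)$. Thus, $A\neq\emptyset$, a contradiction.

\textbf{Towards the condition on patterns:}
Each $B'_h$ \emph{absorbs} $B_h$. By this we mean that $f$ returns an element of $B'_h$ if all its arguments are in $B_h$ and at most one is outside $B'_h$. This holds initially. It is preserved by a shrinking step, as one sees by lifting the arguments to tuples of $R$, all but one of them in $\prod_jB'_{h_j}$.

Let $a\in B'_h$, and let $p,q,J,C$ be as in Lemma~\ref{lem:walks}. Since $\JJ'$ is arc consistent, the pattern $kJ(p+q)+p$ has a realization $U$ in $\JJ'$ starting at $a$, and a realization $V$ in $\JJ'$ ending at $a$. By Lemma~\ref{lem:walks}, both take values in $C$ at the ends of each copy of $J(p+q)$. Also, any two values in $C$ are joined by a realization of $J(p+q)$ in $\JJ$.

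For $i=1,\ldots,k$, we can therefore form a realization in $\JJ$ from $a$ to $a$ that follows $U$ before the $i$th copy of $J(p+q)$ and follows $V$ after it. At each step, at most one of these $k$ realizations is outside $\JJ'$. Applying $f$ gives a realization in $\JJ'$ from $a$ to $a$, as required.
\end{proof}

We now combine labels and rounding.

\begin{lemma}\label{lem:template}
Suppose that all $n\geqslant2$ variables are revealed at the start.
\begin{enumerate}[label=(\roman*)]
\item\label{t:bw} If $\Gamma$ is preserved by an idempotent $\SD$ algebra, some deterministic algorithm makes $O(n\log^8n)$ changes.
\item\label{t:nu} If $\Gamma$ has a near-unanimity polymorphism, some deterministic algorithm with predictions makes $O((\eta+1)\log^8n)$ changes on inputs with error $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega=D^n$, and let $S_t$ be the successive solution sets, ignoring requests that leave the set unchanged. Use one index $(v,A)$ for each variable $v$ and each $A\subseteq D$, with $E_{v,A}=\{x\mid x_v\in A\}$. The sets $W_{v,A}$ and $\eps$ are chosen below. Run the algorithm of Theorem~\ref{thm:labels}.

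By~\ref{L1} and~\ref{L2}, the projection of $S_t$ to any tuple of at most $r$ variables, together with their functions $z_t(v,\cdot)$, is a labeled relation. There are only finitely many possible sequences $(S_t)$. So we can form the instance $\JJ$ from all labeled relations that arise on any input, and fix a solution $F$ of it in advance. At time $t$, give $v$ the value $F(z_t(v,\cdot))$. This satisfies every revealed constraint, since the projection of $S_t$ to its variables is contained in its relation. A variable changes only if one of its labels does.

\textbf{Towards~\ref{t:bw}:}
Let $W_{v,A}=\Omega$ and $\eps=\frac12$, and take $F$ from Lemma~\ref{lem:walks}. Then $m=2^{|D|}n$, and~\ref{L4} counts all label changes.

\textbf{Towards~\ref{t:nu}:}
Let $W_{v,A}=\{x\mid x_v\neq\hat x_v\}$, so that $m=2^{|D|}\eta$. Take $\eps$ and $F$ from Lemma~\ref{lem:pinned}. If $\mu_t(W_{v,A})<\eps$, then $z_t(v,\{\hat x_v\})\geqslant1-2\eps$, and $v$ gets the value $\hat x_v$. Hence, \ref{L3} bounds the changes at time $0$, and~\ref{L4} bounds all later changes.
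\end{proof}

\section{Online CSPs without Predictions}

\subsection{Languages of Bounded Width}

We strengthen Lemma~\ref{lem:template}\ref{t:bw} to a bound for every single variable, by making variables that change often more expensive.

\begin{lemma}\label{lem:bw}
If $\Gamma$ has bounded width, then $\ch_\Gamma(n)=O(\log^9n)$.
\end{lemma}
\begin{proof}
Replace $\Gamma$ by its core and add the equality relation. By Theorem~\ref{thm:known}\ref{k:bw}, Lemma~\ref{lem:template}\ref{t:bw} applies. Assume first that $n$ is known. Simulate that algorithm on $n$ real and $n$ spare variables. It makes at most $nb$ changes, for an integer $b=O(\log^8n)$.

Each real variable $v$ has a \emph{cloud}, initially $\{v\}$. After each simulated request, consider every $v$ whose number of changes has just reached a multiple of $b+1$. Double the clouds of these variables in one further request, which sets unused spare variables equal to them. Repeat until no cloud is due to be doubled.

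Before a cloud of size $c$ is doubled, all its members have changed together at least $b$ times since it reached that size. So the $c$ spare variables needed are paid for by $bc$ changes, and the $n$ spare variables never run out. Each cloud is thus doubled at most $\log_2(n+1)$ times, and each real variable changes $O(b\log n)$ times.

If $n$ is unknown, use the guesses $2^{2^i}$, and restart when a guess is exceeded. The bounds for the successive guesses grow geometrically, and the last guess is $O(n^2)$.
\end{proof}

\begin{lemma}\label{lem:notwidth1}
If $\Gamma$ does not have width~1, then $\ch_\Gamma(n)=\Omega(\log n)$.
\end{lemma}
\begin{proof}
Each variable gets a nonempty \emph{type} $B\subseteq D$. The adversary builds a forest. For each type, it keeps a pool of $M$ variables, and all pool variables lie in different components. Initially, $M=\lfloor n/2^{|D|}\rfloor$ and there are no constraints.

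In a round, let $F(B)$ be the most common current value in the pool of type $B$. Then~\eqref{eq:width1} fails for some $R'\subseteq R$. Reveal $M'=\lfloor M/(2r|D|)\rfloor$ constraints with relation $R$ on disjoint tuples of distinct pool variables. In each tuple, the $i$th variable has type $\pr_iR'$ and value $F(\pr_iR')$.

The algorithm must change a variable in each new constraint. Select one such variable per constraint. At least $M'/r$ of them have the same type, and they become the pool of that type. The other pools keep their unused variables, and all pools are trimmed to size $\lfloor M'/r\rfloor$.

The instance is a forest, and restricting each relation to its $R'$ makes it arc consistent. So it is satisfiable. There are $\Omega(\log n)$ rounds, and some type is selected in a constant fraction of them. The variables in its final pool changed in every one of those rounds.
\end{proof}

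\subsection{Languages of Unbounded Width}

For the remaining languages, we embed a string guessing game in which every wrong guess costs $\Omega(n)$ changes.

\begin{lemma}\label{lem:notbw}
If $\Gamma$ does not have bounded width, then every randomized algorithm makes $\Omega(n^2)$ changes in expectation on some input with $O(n)$ variables and constraints.
\end{lemma}
\begin{proof}
Take $p$, $m$, $\enc$, $\dec$, and the formulas from Theorem~\ref{thm:known}\ref{k:bw}. For a constant $\alpha>0$ and all large even $n$, there is a bipartite graph with $n$ left vertices, $n/2$ right vertices, and $O(n)$ edges that has the following property: for every nonempty set of at most $\alpha n$ left vertices, some right vertex has exactly one neighbor in the set~\cite{SS96}. Require the values at the neighbors of each right vertex to sum to zero. This defines a linear code in $\ZZ_p^n$ of dimension at least $n/2$ and distance greater than $\alpha n$. Using partial sums, we describe it by $O(n)$ equations $x+y=z$, whose arguments are unknowns or constants.

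We translate such equations to $\Gamma$ without using equality. Introduce a \emph{global} variable $\gamma_d$ for each $d\in D$. Let $\enc_i\colon\ZZ_p\to D$ be the $i$th coordinate of $\enc$. A constant $a$ is represented by the tuple $(\gamma_{\enc_i(a)})_{i\leqslant m}$, on which we impose the formula for $x=a$. An unknown $x$ is represented by a tuple whose $i$th entry is $\gamma_d$ if $\enc_i$ is constantly $d$, and a variable named $(x,\enc_i)$ otherwise. For each equation, impose the formula for $x+y=z$ on the three tuples, with fresh quantified variables.

Equalities involving quantified variables are removed by substitution. Each remaining equality holds for the encodings of all tuples of the relation. For the relation $x=a$, its two sides are then the same global variable. In $x+y=z$, any two arguments can take any pair of values. So an equality within one argument joins two equal coordinate functions, and an equality between arguments joins two equal constant ones. Again the two sides are the same variable, and the equality can be dropped. Every solution of the equations encodes to a solution of this instance, and every solution of the instance decodes to a solution of the equations.

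The adversary reveals the instance for the code and picks a uniformly random codeword $w$. There are $n/2$ coordinates on which $w$ is uniform. Fix a constant $b$ with $p^b\geqslant2|D|^{|D|}$. In each round, the adversary reveals $b$ of these coordinates, through the equations $x_i+0=w_i$.

Consider the algorithm's assignment before a round. Together with each of the $|D|^{|D|}$ settings of the global variables, its other values decode to a word in $\ZZ_p^n$. At most one codeword is within distance $\alpha n/2$ of each such word. With probability at least $\frac12$, the round excludes all of these codewords. Then, however the algorithm sets the global variables, it must change a nonglobal variable for at least $\alpha n/2$ unknowns. Summing over the $\Omega(n)$ rounds gives $\Omega(n^2)$ expected changes, and so the bound holds for some fixed $w$.
\end{proof}

These lemmas give the first trichotomy.

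\begin{theorem}\label{thm:without}
Let $\Gamma$ be any constraint language.
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma$ has width~1, then $\ch_\Gamma(n)\leqslant|D|-1$.
\item If $\Gamma$ has bounded width but not width~1, then $\ch_\Gamma(n)$ is $\Omega(\log n)$ and $O(\log^9n)$.
\item Otherwise, $\ch_\Gamma(n)=\Omega(n)$, and the optimal expected total number of changes of a randomized algorithm on $n$ variables is $\Theta(n^2)$.
\end{enumerate}
\end{theorem}
\begin{proof}
\textbf{Towards (i):}
Let $B_v$ be the set of values that $v$ takes in the current solutions, and give $v$ the value $F(B_v)$. By~\eqref{eq:width1}, this is a solution. Each $B_v$ shrinks at most $|D|-1$ times.

\textbf{Towards (ii):}
Combine Lemmas~\ref{lem:bw} and~\ref{lem:notwidth1}.

\textbf{Towards (iii):}
The lower bounds follow from Lemma~\ref{lem:notbw}. For the upper bound, order $D^n$ uniformly at random, and always hold the first member of the solution set $S_t$. It is replaced at time $t$ with probability $1-|S_t|/|S_{t-1}|\leqslant\ln(|S_{t-1}|/|S_t|)$. These probabilities sum to at most $n\ln|D|$, and each replacement costs at most $n$ changes.
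\end{proof}

\section{Online CSPs with Predictions}

\subsection{Upper Bounds}

We first remove the dependence on $n$ from Lemma~\ref{lem:template}\ref{t:nu}.

\begin{lemma}\label{lem:nu}
If $\Gamma$ has a near-unanimity polymorphism, then $\cost_\Gamma(\eta)=O(\eta\log^8(\eta+2))$.
\end{lemma}
\begin{proof}
The algorithm works in phases. In phase $i$, it simulates the algorithm of Lemma~\ref{lem:template}\ref{t:nu} on variables called \emph{slots}, with $n_i=2^{2^i}$ slots for each predicted value. A real variable is either \emph{bound} to a slot, whose value it copies, or it holds its prediction.

As long as some revealed constraint is violated, bind its unbound variables to unused slots with the same predictions, and pass the constraint to the simulation. If $\lfloor n_i/r\rfloor$ constraints have already been passed in this phase, unbind all variables and start the next phase instead.

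The simulated input has error at most $\eta$. So phase $i$, including its reset, makes $O((\eta+1)\log^8n_i)$ real changes. Every constraint that is passed causes a real change. Hence, a completed phase has $n_i=O((\eta+1)\log^8n_i)$, which implies $n_i=O((\eta+1)^2)$. The last phase therefore has $n_i=O((\eta+1)^4)$. The bounds for the phases grow geometrically and sum to $O((\eta+1)\log^8(\eta+2))$. If $\eta=0$, no constraint is ever violated, and nothing changes.
\end{proof}

With finite duality, the relaxation method for linear inequalities~\cite{A54} avoids the logarithms.

\begin{lemma}\label{lem:fd}
If $\Gamma^c$ has finite duality, then $\cost_\Gamma(\eta)=O(\eta)$.
\end{lemma}
\begin{proof}
Let $b$ bound the number of constraints in the trees of Theorem~\ref{thm:known}\ref{k:fd}. Identify $D$ with the vertices of the probability simplex in $\RR^D$. For $R\in\Gamma^c$, let $Q_R$ be the convex hull of the tuples of $R$. Form an infinite instance whose variables are the points of the simplex. It has the constraint $R(y_1,\ldots,y_\ell)$ whenever $(y_1,\ldots,y_\ell)$ is within $\ell_1$-distance $1/b$ of $Q_R$.

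Consider a tree with at most $b$ constraints that maps into this instance. Each variable of the tree has a distribution on $D$. Each constraint has a distribution on its tuples, whose marginals are within total $\ell_1$-distance $1/b$ of the distributions of its variables. Couple these distributions optimally along the edges of the incidence tree. The probability of any disagreement is at most $\frac12$, so the tree is satisfiable. By finite duality and compactness, the infinite instance has a solution $F$. The unary constraints give $F(a)=a$ for all $a\in D$.

The algorithm keeps a point $y_v$ for each variable, initially $\hat x_v$, and holds the values $F(y_v)$. While a constraint $R(v_1,\ldots,v_\ell)$ is violated, it replaces $y$ by its Euclidean projection onto the convex set where $(y_{v_1},\ldots,y_{v_\ell})\in Q_R$. This affects at most $r$ variables. Since the constraint was violated, $y$ moves at least $1/(br\sqrt{|D|})$.

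Let $x$ be a solution of the whole instance closest to $\hat x$. It lies in all these convex sets, so each projection decreases $\|y-x\|_2^2$ by at least $1/(b^2r^2|D|)$. Initially, this quantity is at most $2\eta$.
\end{proof}

\subsection{Lower Bounds}

To force $b$ changes, the adversary may use elements of $D$ as arguments of constraints, even if $\Gamma$ has no constants. For each $a\in D$, it reveals $b$ variables predicted to be $a$, and it imposes each constraint for every substitution of these variables for the constants. As long as the algorithm has made fewer than $b$ changes, one variable for each $a$ is unchanged, so the intended constraints hold. Once it has made $b$ changes, the adversary stops. The extra variables do not increase the error.

\begin{lemma}\label{lem:notfd}
If $\Gamma^c$ does not have finite duality, then $\cost_\Gamma(\eta)=\Omega(\eta\sqrt{\log\eta})$.
\end{lemma}
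\begin{proof}
A \emph{block} is a table for a binary operation. Its entry at $(a,a)$ is the constant $a$, and its other entries are variables. To \emph{tie} two blocks is to impose the constraints~\eqref{eq:tie} on them. Every block is tied to itself, so it always holds an idempotent polymorphism. Its \emph{type} records whether this polymorphism is in the component of $\pi_1$ in the graph of Theorem~\ref{thm:known}\ref{k:fd}. Tied blocks have the same type, and $\pi_1$ and $\pi_2$ have different types.

Fix $T\geqslant2$. We force $T2^{T-1}$ changes. Start with $2^T$ \emph{rows} of level $0$, each with one block at every integer coordinate in $[-3T,3T]$. A block is predicted to be $\pi_1$ if its coordinate is at most $0$, and $\pi_2$ otherwise.

The adversary repeatedly merges two rows $X,Y$ of the same level $i$ into a row of level $i+1$, until one row remains. It translates $X$ by $\zeta$ and $Y$ by $-\zeta$, so that all coordinates become congruent modulo $1$. Then it ties all blocks with equal coordinates into a \emph{cluster}. There are two possible choices of the form $\zeta_0$ and $\zeta_0+\frac12$, with $\zeta_0\in[-\frac12,0]$.

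No block moves more than $T/2$ in total. Hence, in a row of level $i$, each cluster in $[-2T,2T]$ has $2^i$ blocks. The blocks in $[-2T,-T]$ are predicted to be $\pi_1$, and those in $[T,2T]$ are predicted to be $\pi_2$. We show by induction that at least $i2^{i-1}$ changes have been made in each row of level $i$. Consider a merge of $X$ and $Y$.
\begin{itemize}
\item If all clusters of $X$ in $[-2T,2T]$ have the same type, then at least $T2^i\geqslant(i+1)2^i$ blocks of $X$ differ from their predictions. Either choice of $\zeta$ will do.
\item Otherwise, $X$ has clusters of different types at some $x$ and $x+1$ in this interval. The cluster of $Y$ at $x+1+2\zeta_0$ meets the second of them if $\zeta=\zeta_0$, and the first if $\zeta=\zeta_0+\frac12$. Choose $\zeta$ so that it meets one of a different type. This forces $2^i$ further changes, for a total of $(i+1)2^i$.
\end{itemize}

It remains to bound the error. If the adversary stops early, we complete the merges arbitrarily, which cannot decrease the error. Assigning $\pi_1$ to the blocks with final coordinate at most $0$, and $\pi_2$ to the others, gives a solution. In an initial row with total translation $\tau$, this differs from the prediction in at most $|\tau|+1$ blocks.

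Choose an initial row uniformly at random by descending the merge tree. Then $\tau$ is a sum of $T$ martingale differences of absolute value at most $\frac12$, so the mean of $|\tau|$ is at most $\sqrt T/2$. The error is thus $O(2^T\sqrt T)$. Taking the largest $T$ for which this bound is at most $\eta$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:notnu}
If $\Gamma$ has no near-unanimity polymorphism, then $\cost_\Gamma(\eta)=\Omega(\eta^2)$.
\end{lemma}
\begin{proof}
We force $k^2$ changes with error $O(k)$. The adversary reveals tables $g_1,\ldots,g_k$ for ternary operations, with the constraints saying that each is a polymorphism. The entries $g_i(a,a,a)$ and $g_1(a,a,b)$ are the constant $a$, and $g_k(a,b,b)$ is the constant $b$. The entries $g_i(a,b,b)$ and $g_{i+1}(a,a,b)$ are identified. For $a\neq b$, the entry $g_i(a,b,a)$ is a \emph{cloud} of $k$ variables predicted to be $a$. Constraints are imposed for every choice of one member from each cloud. All remaining entries are single variables with arbitrary predictions.

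Initially, all tables are \emph{open}. To \emph{close} $g_i$, the adversary reveals a second polymorphism table that shares the entries $(a,a,b)$ and $(a,b,b)$ with $g_i$. This table has the constant $a$ at $(a,b,a)$, and fresh variables elsewhere.

Suppose that every cloud of every open table has a member with its predicted value. Using these members, and the second table for each closed $g_i$, we obtain operations as in Theorem~\ref{thm:known}\ref{k:nu}. This is impossible. So some open table always has a cloud in which all $k$ members have been changed. The adversary closes that table, unless it is the only open one, and repeats. In the end, every table has such a cloud, which gives $k^2$ changes.

Let $g_j$ be a table that remains open. Assign the first projection to the tables with index less than $j$, the second projection to $g_j$, and the third projection to the tables with index greater than $j$. This is a solution. It agrees with the predictions on all clouds except those of $g_j$, and the tables have only $O(k)$ other variables. So the error is $O(k)$.
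\end{proof}

We collect the bounds of this section in the second trichotomy.

\begin{theorem}\label{thm:with}
Let $\Gamma$ be any constraint language.
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma^c$ has finite duality, then $\cost_\Gamma(\eta)=O(\eta)$.
\item If $\Gamma^c$ does not have finite duality but $\Gamma$ has a near-unanimity polymorphism, then $\cost_\Gamma(\eta)$ is $\Omega(\eta\sqrt{\log\eta})$ and $O(\eta\log^8\eta)$.
\item Otherwise, $\cost_\Gamma(\eta)=\Omega(\eta^2)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Item (i) is Lemma~\ref{lem:fd}, Item (ii) follows from Lemmas~\ref{lem:nu} and~\ref{lem:notfd}, and Item (iii) is Lemma~\ref{lem:notnu}.
\end{proof}

In both lower bounds, all variables can be revealed before any constraint. If $\Gamma=\Gamma^c$, the bounds therefore also hold for algorithms that choose first values freely but make no changes on correct predictions. Such an algorithm must start from the predictions, since the next request could fix every variable to its predicted value.

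If the predictions are regarded as initial values given in the input, we have a classic online problem with optimal cost $\eta$. By~\cite{BBFL25}, the finite levels of the purely online string guessing hierarchy consist of the problems with a constant competitive ratio. So Theorem~\ref{thm:with} shows that this problem lies in a finite level if and only if $\Gamma^c$ has finite duality.

\section{Concluding Remarks and Future Work}

We have classified all finite constraint languages by the number of changes needed to solve them online. Width~1 and bounded width are the boundaries without predictions. Finite duality and near-unanimity are the boundaries with predictions. The two classifications can rank problems in opposite order: Horn 3-SAT is easier than 2-SAT without predictions, and harder with them.

The logarithmic exponents in the two middle classes remain to be determined, and we do not know whether our bounds can be attained in polynomial time. The lower bounds of Theorem~\ref{thm:with} are for deterministic algorithms. Lemma~\ref{lem:notbw} extends the quadratic one to randomized algorithms for languages of unbounded width, since the error is at most the number of variables. The randomized boundary between near-unanimity and bounded width is open. Another direction is to classify problems in which constraints may be violated at a cost, such as 2-SAT Deletion.

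\end{document}
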